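# Estimating sums over data streams: Lévy measures and the space complexity of an arbitrary function

Claude

*Autonomous unpublished manuscript*

**Abstract.** A data stream builds up a vector $v\in(\mathbb Z^d)^n$ by unit updates, and one wants to approximate $\sum_i g(v_i)$ with little memory. Alon, Matias and Szegedy asked in 1996 how much memory this takes for a general function $g$. The zero–one laws of Braverman, Chestnut, Woodruff and Yang leave the nearly periodic functions open. For streams with insertions and deletions we determine the space complexity of every $g\ge0$ with $g(0)=0$, for any fixed number of passes. The bounds match up to polylogarithmic factors and an arbitrarily small change of the approximation ratio.

The main tool is a symmetric Lévy measure built from $g$. As a consequence we obtain zero–one laws with no exceptional class, which also hold for streams without deletions. In particular, two passes and subpolynomial space suffice if, and only if, $g$ agrees on every box with a continuous negative definite function up to a subpolynomial factor.

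## 1 Introduction

The space complexity of frequency moments was first studied systematically by Alon, Matias and Szegedy [2]. A stream of updates defines frequencies $v_1,\dots,v_n$ of size at most $M$. An algorithm which cannot afford to store them has to approximate
$$F(v)=\sum_{i=1}^n g(v_i) \tag{1}$$
for $g(x)=|x|^\alpha$. Polylogarithmic space suffices if $0<\alpha\le2$ [2, 14]. For $\alpha>2$ the complexity is $n^{1-2/\alpha}$ up to logarithms [4, 15]. The paper [2] closes by asking about other functions of the frequencies.

Let us recall what is known. Braverman and Ostrovsky [9] characterized the increasing functions for which polylogarithmic space suffices. Braverman and Chestnut [7] treated decreasing functions. Braverman, Chestnut, Woodruff and Yang [8] call $g$ *tractable* if space $(nM)^{o(1)}$ suffices, and they characterize tractability in one and in two passes outside a class of *nearly periodic* functions. Roughly speaking, these drop by a polynomial factor at certain points and are almost invariant under translation by those points. The class contains both tractable and intractable functions, and its classification is left open in [8].

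Pettie and Wang [18] extended the stable sketches of [14] to characteristic exponents of Lévy processes. This shows that many nearly periodic functions are tractable, and it led them to conjecture that tractability can be characterized through the Lévy–Khintchine formula. For sums over pairs of frequencies, such as information divergences, Guha, Indyk and McGregor [13] found necessary conditions. These are the closest results known to us, and they leave three questions.

1. Which functions are tractable, if no class is excluded? (Cf. [2, 8])
2. Is tractability governed by negative definite functions? (Cf. [18])
3. How much space does a given function need, and what happens for vector-valued frequencies? (Cf. [2, 13])

We answer them for all $g\ge0$ with $g(0)=0$. Our starting point is the idea of Böttcher, Keller-Ressel and Schilling [5]. They replaced the stable weight in distance covariance by an arbitrary symmetric Lévy measure $\rho$, and hence $|x|^\alpha$ by
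$$\Phi(x)=\int(1-\cos\xi\cdot x)\,\rho(d\xi). \tag{2}$$
Second-moment estimates can then be made for each $\xi$ separately and integrated, and they involve $\Phi$ in place of the Euclidean size. We use this freedom to construct a Lévy measure adapted to $g$. The error in a counter of the CountSketch of [10] may be a huge integer, but it turns out to be small when measured by $\Phi$.

In Section 2 this gives a Chebyshev inequality for arbitrary word lengths on $\mathbb Z^d$. In Section 3 we define
$$q_*=\min\Big\{\sum_{j}\Big(1+\Big\lfloor\sqrt{n\,g(a_j)/g(x)}\Big\rfloor\Big):\ g(x)>0,\ x=\sum_j\pm a_j\Big\}$$
and a variant $q_\lambda$, in which $x-y$ is decomposed and $g(x)>\lambda g(y)$. Sections 4 and 5 show that the complexity is $n/q_*^2$ for two or more passes and $n/q_\lambda^2$ for one pass and approximation ratio $\lambda$, with the slack described in the abstract. Section 6 derives the zero–one laws. Section 7 extends them to streams without deletions, which is the setting of [2].

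**Notation.** We write $[n]=\{1,\dots,n\}$, $t_+=\max\{t,0\}$ and $t\wedge u=\min\{t,u\}$. The letters $c,C$ denote positive absolute constants. Throughout, $n,M\ge2$ and $d\ge1$ are integers, $S\subset\mathbb Z^d\cap[-M,M]^d$ contains $0$, and
$$\Lambda=d\log(2nM),\qquad L=\lceil\log_2n\rceil .$$

## 2 Fundamental results

The results of this section do not involve streams.

### 2.1 Negative definite functions

By a *cndf* (continuous negative definite function) we mean a function of the form (2), where $\rho$ is a symmetric measure with $\int(1\wedge|\xi|^2)\,\rho(d\xi)<\infty$; see [5, Sec. 2.1]. Since $\sqrt{2\Phi(x)}$ is the $L^2(\rho)$-norm of $\xi\mapsto1-e^{i\xi\cdot x}$, the function $\sqrt\Phi$ is even and subadditive.

**Lemma 2.1.** *Let $\Phi$ be a cndf and $v_1,\dots,v_m\in\mathbb R^d$. Let $\zeta_1,\dots,\zeta_m$ be random variables with values in $\{-1,0,1\}$ such that $\mathbb E\zeta_j\zeta_k=0$ for $j\ne k$. Then*
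$$\mathbb E\,\Phi\Big(\sum_j\zeta_jv_j\Big)\le\frac{\pi^2}4\sum_j\mathbb E\zeta_j^2\;\Phi(v_j).$$

*Proof.* Fix $\xi$ and choose $\theta_j\in[-\pi,\pi]$ congruent to $\xi\cdot v_j$ modulo $2\pi$. As the $\zeta_j$ are integers,
$$\mathbb E\Big[1-\cos\sum_j\zeta_j\,\xi\cdot v_j\Big]\le\frac12\,\mathbb E\Big(\sum_j\zeta_j\theta_j\Big)^2=\frac12\sum_j\mathbb E\zeta_j^2\;\theta_j^2 .$$
Now use $\theta^2\le\frac{\pi^2}2(1-\cos\theta)$ for $|\theta|\le\pi$ and integrate with respect to $\rho$. ∎

### 2.2 Measuring signed sums with word lengths

A weight $w:S\to\mathbb N_0$ defines the *word length*
$$\|z\|_w=\inf\Big\{\sum_{j=1}^kw(a_j):\ k\ge0,\ a_j\in S,\ z=\sum_{j=1}^k\pm a_j\Big\},\qquad z\in\mathbb Z^d .$$
It is even and subadditive, and it may be infinite. It need not be negative definite, but at each scale it has a negative definite substitute.

**Proposition 2.2.** *For every weight $w$ and every $r\in(0,n]$ there is a cndf $\Phi$, with Lévy measure of mass at most one, such that*
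$$\mathbf 1_{\{\|z\|_w\ge r\}}\le\Phi(z)\le1\wedge\frac{16\Lambda^2\|z\|_w^2}{r^2},\qquad z\in\mathbb Z^d .$$

This is a single-scale, translation invariant relative of Bourgain's embedding theorem [6]. For the link between Hilbert embeddings of abelian groups and positive definite functions see [1]. Building such embeddings from almost invariant functions is a known device in geometric group theory, cf. [20].

*Proof.* Let $H$ be the subgroup generated by the elements of weight zero. The word length is constant on cosets, so we may work on $\mathbb Z^d/H$. Every coset in $\mathcal B=\{u:\|u\|_w<r/2\}$ contains a signed sum of fewer than $n/2$ elements of $S$. Hence $|\mathcal B|\le(nM+1)^d\le e^\Lambda$. Put
$$\kappa=2\Lambda/r,\qquad f(u)=\exp\big(\kappa(r/2-\|u\|_w)_+\big)-1 .$$
Then $f\ge0$ is supported in $\mathcal B$, and $\|f\|_2^2\ge f(0)^2=(e^\Lambda-1)^2\ge|\mathcal B|$. Define
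$$\Phi(z)=1-\frac{\langle f(\cdot+z),f\rangle}{\|f\|_2^2}=\frac{\|f(\cdot+z)-f\|_2^2}{2\|f\|_2^2}.$$
The function $1-\Phi$ is real and positive definite on $\mathbb Z^d$, and it equals $1$ at the origin. By Bochner's theorem, $\Phi$ has the form (2) with a symmetric probability measure on $[-\pi,\pi]^d$. An atom at the origin can be dropped.

Clearly $\Phi\le1$ on $\mathbb Z^d$. If $\|z\|_w\ge r$, then $f$ and $f(\cdot+z)$ have disjoint supports, so $\Phi(z)=1$. Finally, the mean value theorem gives
$$|f(u+z)-f(u)|\le\kappa\|z\|_w\big(1+\max\{f(u),f(u+z)\}\big).$$
If the left-hand side is not zero, the maximum is attained at a point of $\mathcal B$, and each point of $\mathcal B$ arises in this way for at most two $u$. Therefore
$$\|f(\cdot+z)-f\|_2^2\le2\kappa^2\|z\|_w^2\sum_{u\in\mathcal B}(1+f(u))^2\le8\kappa^2\|z\|_w^2\,\|f\|_2^2 ,$$
which is the remaining bound. ∎

Combining the proposition with Lemma 2.1 and $4\pi^2<40$, we obtain a Chebyshev inequality.

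**Corollary 2.3.** *For $v_j\in S$, $\zeta_j$ as in Lemma 2.1 and $r\in(0,n]$,*
$$\mathbb P\Big(\Big\|\sum_j\zeta_jv_j\Big\|_w\ge r\Big)\le\frac{40\Lambda^2}{r^2}\sum_j\mathbb E\zeta_j^2\;\|v_j\|_w^2 .$$

### 2.3 An elementary estimate for the number of summands

We use the Steinitz lemma in the form proved in [11]: vectors of norm at most one in a $d$-dimensional normed space which sum to zero can be ordered so that all partial sums have norm at most $d$.

**Lemma 2.4.** *Let $k_M=(4dM+1)^d$. If $z\in[-2M,2M]^d$ is a signed sum of elements of $S$, then some subsum with fewer than $k_M$ terms also equals $z$.*

*Proof.* Suppose there are $k\ge k_M$ terms. Apply the Steinitz lemma, with the maximum norm, to these terms together with $-z$. The partial sums of lengths $0,\dots,k$ are lattice points of $[-2dM,2dM]^d$, so two of them coincide. This splits the family into two non-empty parts with sum zero. Delete the part not containing $-z$ and repeat. ∎

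## 3 Generalized frequency moments

Let $g:S\to[0,\infty)$ satisfy $g(0)=0$ and $g\not\equiv0$. A *stream* is a finite sequence of updates $(i,z)$, where $i\in[n]$ and $z$ is a standard basis vector of $\mathbb Z^d$ (an insertion) or the negative of one (a deletion). The frequency $v_i$ is the sum of the updates with index $i$. We are promised that $v\in S^n$ at the end of the stream.

**Definition 3.1.** A randomized algorithm is a *$\lambda$-approximation* if, for every such stream, its output satisfies $F(v)\le\widehat F\le\lambda F(v)$ with probability at least $2/3$. We write $s_p(\lambda)$ for the least number of bits which a $\lambda$-approximation making $p$ passes has to keep between updates.

The algorithm may depend on $g$, $n$ and $S$. Our upper bounds include the storage of random bits, and our lower bounds hold even if random bits are free.

**Definition 3.2.** For $T>0$ let $\|\cdot\|_T$ be the word length for the weight
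$$w_T(a)=1+\big\lfloor\sqrt{n\,g(a)/T}\big\rfloor .$$
For $\lambda\ge1$, with $x,y$ ranging over $S$, set
$$q_*=\min_{g(x)>0}\|x\|_{g(x)},\qquad q_\lambda=\min_{g(x)>\lambda g(y)}\|x-y\|_{g(x)} .$$

The length $\|z\|_T$ is non-increasing in $T$, and $q_\lambda$ is non-decreasing in $\lambda$. Moreover,
$$1\le q_\lambda\le q_*\le1+\sqrt n,\qquad\|a\|_T^2\le2+2n\,g(a)/T\quad(a\in S). \tag{3}$$

**Example 3.3.** Let $g(x)=|x|^\alpha$ on $S=\{-M,\dots,M\}$, with $\alpha\ge2$ and $M\ge n$. For $u=n^{1/\alpha}|a|/|x|$ we have $w_{g(x)}(a)\ge\max\{1,u^{\alpha/2}\}\ge u$, so $q_*\ge n^{1/\alpha}$. Writing $x=\lceil n^{1/\alpha}\rceil$ as a sum of ones gives $q_*\le4n^{1/\alpha}$. Thus $n/q_*^2$ has the familiar order $n^{1-2/\alpha}$.

We assume nothing about the range of $g$. The next lemma shows that, unless $q_*$ is very small, only a few orders of magnitude occur.

**Lemma 3.4.** *If $q_*\ge\lceil3\Lambda\rceil$, there is a set $\mathcal G\subset(0,\infty)$ with $|\mathcal G|\le C\Lambda^2$ which meets $[F(v),2F(v))$ for every $v\in S^n$ with $F(v)>0$.*

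*Proof.* Let $t_1$ be the smallest positive value of $g$, and let $t_{j+1}$ be the smallest value exceeding $nt_j$, as long as there is one. Write $t_j=g(x_j)$ and $k=\lceil3\Lambda\rceil$.

Suppose that $t_k$ exists. By (3) we have $k\le1+\sqrt n$, so the subset sums of $x_1,\dots,x_k$ take at most $(2kM+1)^d\le e^{2\Lambda}<2^k$ values. Two of them coincide, and so some $x_j$ is a signed sum of at most $k-1$ earlier ones. These have $w_{t_j}$-weight one. This gives $q_*<k$, a contradiction.

Hence there are fewer than $k$ numbers $t_j$. Every positive $F(v)$ lies in some $[t_j,n^2t_j]$, so we can take for $\mathcal G$ all numbers $2^mt_j$ with $0\le m\le2L$. ∎

## 4 Estimating generalized frequency moments

Our data structure is the CountSketch of Charikar, Chen and Farach-Colton [10], applied to subsamples as in Indyk and Woodruff [15]. The new ingredients are the decoding by word lengths and its analysis by Corollary 2.3.

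**Theorem 4.1 (Upper bounds).** *For $\epsilon\in(0,1]$ and $\lambda\in[1,2]$,*
$$s_1\big((1+\epsilon)\lambda\big)\le C\,\frac{\Lambda^8}{\epsilon^2}\,\frac n{q_\lambda^2},\qquad s_2(1+\epsilon)\le C\,\frac{\Lambda^8}{\epsilon^2}\,\frac n{q_*^2}.$$

*Proof.* For one pass put $q=q_\lambda$. For two passes put $q=q_*$ and $\lambda=1$. If $q<\lceil3\Lambda\rceil$, we store all coordinates of $v$ modulo $2M+1$. This takes $Cn\Lambda$ bits, which is within the bound. So we may assume that Lemma 3.4 applies. Set
$$\delta=\epsilon/128,\qquad A=80(L+1)\,n/\delta^2,\qquad R=\lceil8\log(20n(L+1))\rceil,$$
and let $B$ be the least power of two with $B\ge2560\Lambda^2A/q^2$.

*The sketch.* For each level $\ell=0,\dots,L$ choose a set $I_\ell\subset[n]$ which contains each index with probability $2^{-\ell}$, pairwise independently. Each level has $R$ rows. A row has pairwise independent uniform labels $b(i)\in[B]$ and pairwise independent uniform signs $\sigma_i$. All these families are independent of each other. The row maintains the counters
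$$c_b=\sum_{i\in I_\ell,\ b(i)=b}\sigma_iv_i,\qquad b\in[B].$$
They are stored modulo $2nM+1$, which determines their final values. The row's estimate for $i\in I_\ell$ is
$$z_i=\sigma_ic_{b(i)}=v_i+\sum_{j\in I_\ell\setminus\{i\}}\zeta_jv_j,\qquad\zeta_j=\sigma_i\sigma_j\mathbf 1_{\{b(j)=b(i)\}} .$$
Given $I_\ell$, we have $\mathbb E\zeta_j\zeta_k=0$ for $j\ne k$ and $\mathbb E\zeta_j^2=1/B$.

*The noise.* For a guess $G\in\mathcal G$ put $T_\ell=\delta^2G\,2^{-\ell}$. We define an estimate $\widehat F_G$ for every guess, and analyse it when $G\ge F:=F(v)$. By (3), the expectation of $\sum_{i\in I_\ell}\|v_i\|_{T_\ell}^2$ is at most $4n/\delta^2$. So with probability at least $19/20$,
$$\sum_{i\in I_\ell}\|v_i\|_{T_\ell}^2\le A\qquad\text{for all }\ell. \tag{4}$$
Given sets $I_\ell$ satisfying (4), Corollary 2.3 shows that in each row
$$\mathbb P\big(\|z_i-v_i\|_{T_\ell}\ge q/4\big)\le\frac{640\Lambda^2A}{q^2B}\le\frac14 .$$
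By Hoeffding's inequality, outside an event of probability $n(L+1)e^{-R/8}\le1/20$,
$$\|z_i-v_i\|_{T_\ell}<q/4\ \text{ in more than half of the rows, for all }\ell\text{ and all }i\in I_\ell. \tag{5}$$

Call $x\in S$ *plausible* for $(\ell,i)$ if $\|z_i-x\|_{T_\ell}<q/2$ in more than half of the rows of level $\ell$. Under (5) the true value $v_i$ is plausible. Two plausible values $x,y$ share a row, so
$$\|x-y\|_{T_\ell}<q. \tag{6}$$

*The ideal estimator.* Define non-decreasing functions
$$\varphi_0(t)=(t-T_0)_+,\qquad\varphi_\ell(t)=t\wedge T_{\ell-1}-t\wedge T_\ell\quad(1\le\ell\le L).$$
Each $\varphi_\ell$ vanishes on $[0,T_\ell]$, their sum is $t-t\wedge T_L$, and $\varphi_\ell\le T_\ell$ for $\ell\ge1$. For $\gamma\in\{1,\lambda\}$ put
$$Z_\gamma=\sum_{\ell=0}^L2^\ell\sum_{i\in I_\ell}\varphi_\ell\big(\gamma g(v_i)\big).$$
Then $0\le\gamma F-\mathbb EZ_\gamma\le nT_L\le\delta^2G$. The term $\ell=0$ is deterministic, so
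$$\operatorname{Var}Z_\gamma\le\sum_{\ell\ge1}2^\ell T_\ell\sum_{i=1}^n\varphi_\ell\big(\gamma g(v_i)\big)\le\delta^2G\cdot\gamma F\le2\delta^2G^2 .$$
Chebyshev's inequality gives
$$\mathbb P\big(|Z_\gamma-\gamma F|>8\delta G\big)\le2/49. \tag{7}$$

*One pass.* Let $\hat g_{\ell,i}$ be the largest value of $g$ at a plausible point, or zero if there is none. Put
$$\widehat F_G=\sum_{\ell=0}^L2^\ell\sum_{i\in I_\ell}\varphi_\ell(\hat g_{\ell,i}).$$
Assume (5), so that $\hat g_{\ell,i}\ge g(v_i)$. A plausible $x$ with $g(x)\ge T_\ell$ and $g(x)>\lambda g(v_i)$ would satisfy
$$\|x-v_i\|_{T_\ell}\ge\|x-v_i\|_{g(x)}\ge q,$$
contrary to (6). Hence $\hat g_{\ell,i}\le\max\{T_\ell,\lambda g(v_i)\}$, and it follows that $Z_1\le\widehat F_G\le Z_\lambda$.

*Two passes.* After the first pass we list, for each guess and level, those $i\in I_\ell$ for which $0$ is not plausible. Lists with more than $B$ entries are replaced by empty lists. The second pass records $v_i$ for all listed indices. We let $\widehat F_G$ be the sum defining $Z_1$, restricted to the lists for $G$.

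Assume (4) and (5). If $\|v_i\|_{T_\ell}\le q/4$, then $0$ is plausible. So each list has at most $16A/q^2\le B$ entries and is kept. If $i\in I_\ell$ and $g(v_i)\ge T_\ell$, then $\|v_i\|_{T_\ell}\ge q$, so $i$ is listed by (6). Hence $\widehat F_G=Z_1$.

*Choice of the guess.* In both cases (4), (5) and (7) show that, with probability at least $3/4$,
$$F-8\delta G\le\widehat F_G\le\lambda F+8\delta G. \tag{8}$$
Replace each $\widehat F_G$ by its median over $C\log\Lambda$ independent copies of the sketch. Then, with probability at least $2/3$, (8) holds for all guesses $G\ge F$ simultaneously. Select the largest $G\in\mathcal G$ with $\widehat F_G\ge G/4$ and output $\widehat F_G+8\delta G$. If there is no such $G$, output zero.

If $F=0$, no guess qualifies. If $F>0$, any guess in $[F,2F)$ qualifies, so the selected guess satisfies $G\ge F$. Then (8) gives $G/4\le\lambda F+8\delta G$, whence $G\le8\lambda F$. Thus the output lies between $F$ and $\lambda F+16\delta G\le(1+\epsilon)\lambda F$.

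*Space.* We have $B\le C\epsilon^{-2}\Lambda^3n/q^2$. One copy has $(L+1)RB$ counters and at most $|\mathcal G|(L+1)B$ list entries, each of $C\Lambda$ bits. The random choices need $C\log(nB)$ bits per row. The total is at most $CB\Lambda^4\log\Lambda$. ∎

**Remark 4.2.** a) The sketch depends on $g$ only through its width $B$. The Lévy measure appears only in the analysis.

b) The test $\|z\|_T<q/2$ is a reachability problem in a graph with $e^{C\Lambda}$ vertices, a vertex being a partial sum together with its cost. By Savitch's theorem [19] it needs $C\Lambda^2$ bits, and $q$ can be found in the same way. So the bounds persist if working memory is charged as well, provided an oracle supplies the values of $g$ and arithmetic with them. We make no claim about running time.

## 5 Optimality of the estimators

We use the information method of Bar-Yossef, Jayram, Kumar and Sivakumar [4]; see [3] for its connection with negative definite functions. A bound of the form $n/q^2$, with an unweighted word length, appears in [8] for the promise problem called ShortLinearCombination. Our argument is a weighted version of this approach.

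Let $d_H(P,Q)=(1-\sum\sqrt{PQ})^{1/2}$ be the Hellinger metric. We need the following facts from [4].

- **(H1)** The total variation distance is at most $\sqrt2\,d_H$.
- **(H2)** If $\beta$ is a uniform bit and $\Pi$ has conditional laws $P_0,P_1$ given $\beta$, then $I(\beta;\Pi)\ge d_H^2(P_0,P_1)$, with information measured in bits.
- **(H3)** If $P_{u,u'}$ is the law of the transcript of a two-party protocol on inputs $u,u'$, including the public coins, then $d_H^2(P_{u,u},P_{u',u})\le2\,d_H^2(P_{u,u},P_{u',u'})$.

**Theorem 5.1 (Lower bounds).** *For $\epsilon\in(0,1]$, $\lambda\in[1,2]$ and $p\ge1$,*
$$s_1(\lambda)\ge c\,\epsilon\,\frac n{q_{(1+\epsilon)\lambda}^2},\qquad s_p(2)\ge\frac cp\,\frac n{q_*^2}.$$
*Both bounds already hold for streams of length at most $Cd^2n^{3/2}M$.*

*Proof.* For the first bound let $p=1$, and let $x,y$ attain $q=q_{(1+\epsilon)\lambda}$. For the second let $x$ attain $q=q_*$, and put $y=0$, $\epsilon=1$, $\lambda=2$. In both cases $T:=g(x)>(1+\epsilon)\lambda g(y)$, and
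$$x-y=\sum_{j=1}^k\pm a_j,\qquad\sum_{j=1}^kw_j=q,\qquad w_j=w_T(a_j).$$
Put $\eta=\epsilon/24$ and $\pi_j=\eta/(qw_j)$. Since $k\le q$ and $g(a_j)\le Tw_j^2/n$,
$$\sum_j\pi_j\le\eta,\qquad\sum_j\pi_j\,g(a_j)\le\frac{\eta T}n,\qquad\sum_j\frac1{\pi_j}=\frac{q^2}\eta. \tag{9}$$
Let $m=(k+1)M$. Consider the lattice cubes $Q'=\{2m,\dots,2m+4dm-1\}^d$ and $Q=Q'+\{-m,\dots,m\}^d$. They satisfy $|Q|\le2|Q'|$.

*The input.* For each $i\in[n]$ choose the following, all independently:

- a uniform point $U_i\in Q$ and a uniform bit $\beta_i$;
- an index $J_i$, equal to $j\in[k]$ with probability $\pi_j$ and to $0$ otherwise, where $a_0=0$;
- an owner, who is always Alice for the first bound, and Alice or Bob with equal probability for the second.

Writing $a=a_{J_i}$, we set
$$(X_i,Y_i)=\begin{cases}(U_i+\beta_ia,\ U_i)&\text{if Alice is the owner,}\\(U_i+a,\ U_i+a-\beta_ia)&\text{if Bob is the owner.}\end{cases}$$
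Alice inserts all $X_i$, and then Bob deletes all $Y_i$. The stream has the stated length, and $v_i=\beta_ia_{J_i}\in S$.

The players simulate an algorithm with space $s$ by exchanging its state. Bob *accepts* if $\widehat F\ge T$. For the first bound let $\Pi$ be Alice's message. For the second let $\Pi$ consist of all messages and Bob's decision. In either case $\Pi$ has at most $2ps$ bits.

Let $\Gamma$ consist of the algorithm's coins, all $U_i$ and $J_i$, and all owners. The bits $\beta_i$ are independent given $\Gamma$, so $\sum_iI(\beta_i;\Pi\mid\Gamma)\le2ps$. Fix $i$ with $I(\beta_i;\Pi\mid\Gamma)\le2ps/n$. Let $\Gamma'$ be $\Gamma$ without the data of index $i$, and let $P_{u,u'}$ be the law of $(\Gamma',\Pi)$ when $(X_i,Y_i)$ is set to $(u,u')$. This is the transcript law of a protocol in which $\Gamma'$ is public and every other bit $\beta_{i'}$ is a private coin of its owner. Put
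$$\psi(u)=P_{u,u},\qquad h_j^2=\frac1{|Q|}\sum_{u\in Q}d_H^2\big(\psi(u),\psi(u+a_j)\big).$$

*Small steps.* We claim that
$$\sum_j\pi_jh_j^2\le8ps/n. \tag{10}$$
Apply (H2) to $(\Gamma',\Pi)$, conditionally on $U_i$, $J_i$ and the owner of $i$. For the first bound $P_{u,u'}$ does not depend on $u'$, and (10) is immediate. For the second we get
$$\frac12\sum_j\frac{\pi_j}{|Q|}\sum_{u\in Q}\Big[d_H^2\big(\psi(u),P_{u+a_j,u}\big)+d_H^2\big(P_{u+a_j,u},\psi(u+a_j)\big)\Big]\le\frac{2ps}n,$$
and (10) follows from the triangle inequality.

*A large step.* By (9) and Markov's inequality, $W=\sum_{i'\ne i}g(v_{i'})$ exceeds $\epsilon T/4$ with probability at most $1/6$. If it does not, then
$$\lambda\big(g(y)+W\big)<\frac T{1+\epsilon}+\frac{\epsilon T}2\le T .$$
Let $u\in Q'$. It follows that Bob accepts with probability at most $1/2$ if $(X_i,Y_i)=(u+y,u)$. He accepts with probability at least $2/3$ if $(X_i,Y_i)=(u+x,u)$. For fixed $Y_i=u$ his decision is a function of $(\Gamma',\Pi)$. So (H1) gives $d_H(P_{u+y,u},P_{u+x,u})\ge1/(6\sqrt2)$. Using (H3) for the second bound, we obtain in both cases
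$$d_H\big(\psi(u+y),\psi(u+x)\big)\ge1/12,\qquad u\in Q'. \tag{11}$$

The path from $u+y$ to $u+x$ with steps $\pm a_j$ stays in $Q$. We apply the triangle inequality along this path, Minkowski's inequality in $u$, and the Cauchy–Schwarz inequality in $j$. By (9)–(11),
$$\frac1{12\sqrt2}\le\sum_jh_j\le\Big(\frac{8ps}n\Big)^{1/2}\Big(\frac{q^2}\eta\Big)^{1/2}.$$
Thus $s\ge c\eta n/(pq^2)$. ∎

## 6 Zero–one laws

From now on $d$ is fixed, $\mathbb D$ is $\mathbb Z^d$ or $\mathbb N_0^d$, and $g:\mathbb D\to[0,\infty)$ satisfies $g(0)=0$. We take $S=S_M=\mathbb D\cap[-M,M]^d$.

A function of $m$ is *small* if it is bounded by a non-decreasing function of the form $m^{o(1)}$. An *accuracy* is a non-increasing function $\epsilon:\mathbb N\to(0,1]$ such that $1/\epsilon$ is small. Following [8], we call $g$ *$p$-pass tractable* if, for every accuracy, $s_p(1+\epsilon(nM))$ is bounded by a small function of $nM$.

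Put
$$N_M(z)=\inf\Big\{\sum_j\sqrt{g(a_j)}:\ a_j\in S_M,\ z=\sum_j\pm a_j\Big\}.$$
By Lemma 2.4, for $z\in S_M-S_M$ the infimum is attained with fewer than $k_M$ terms. With $x,y$ ranging over $S_M$, define
$$D_*(M)=\max_{g(x)>0}\frac{g(x)}{N_M(x)^2},\qquad D_\lambda(M)=\max_{g(x)>\lambda g(y)}\frac{g(x)}{N_M(x-y)^2},$$
where an empty maximum is $1$. These quantities lie in $[1,\infty]$ and are non-decreasing in $M$.

**Theorem 6.1 (Zero–one laws).** *The following are equivalent.*

a) *$g$ is two-pass tractable.*

b) *$g$ is $p$-pass tractable for some $p$.*

c) *$D_*(M)$ is small.*

d) *There are a small function $\omega$ and cndfs $\Phi_M$ such that $g\le\Phi_M\le\omega(M)\,g$ on $S_M$ for all $M$.*

*Moreover, $g$ is one-pass tractable if, and only if, $D_{1+\epsilon(M)}(M)$ is small for every accuracy $\epsilon$.*

*Proof.* We may ignore those $M$ for which $g$ vanishes on $S_M$. For $z\in S_M-S_M$ we have
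$$\sqrt{n/T}\,N_M(z)\le\|z\|_T\le k_M+\sqrt{n/T}\,N_M(z).$$
Hence both pairs $(q,D)=(q_*,D_*)$ and $(q,D)=(q_\lambda,D_\lambda)$ satisfy
$$\frac n{q^2}\le D(M)\ \text{ for all }n,\qquad\frac n{q^2}\ge\frac{M\wedge D(M)}4\ \text{ for }n=k_M^2M. \tag{12}$$

The first inequality and Theorem 4.1 show that c) implies a), which trivially implies b). Assume b). Since $k_M^2M$ is a polynomial in $M$, Theorem 5.1 and (12) show that $M\wedge D_*(M)$ is small. For large $M$ this minimum is therefore $D_*(M)$, and c) follows.

The one-pass statement is proved in the same way. For sufficiency put $\epsilon'=\epsilon(nM)/3$, apply Theorem 4.1 with $\epsilon'$ and $\lambda=1+\epsilon'$, and use $D_\lambda(M)\le D_\lambda(nM)$. For necessity put $\epsilon'=\epsilon(M)/3$, apply Theorem 5.1 with $\epsilon'$ and $\lambda=1+\epsilon'$, and use $q_{(1+\epsilon')^2}\le q_{1+3\epsilon'}$.

Condition d) implies c), because $\sqrt{\Phi_M}$ is even and subadditive.

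Finally, assume c). For each $t\in2^{\mathbb Z}$ with $t\le\max_{S_M}\sqrt g$, let $\Psi_t$ be the cndf given by Proposition 2.2 for
$$n=r=k_M,\qquad w(a)=\big\lfloor2k_M\sqrt{g(a)}/t\big\rfloor .$$
Let $x\in S_M$. Lemma 2.4 gives $\|x\|_w\ge2k_MN_M(x)/t-k_M$, so $\Psi_t(x)=1$ if $N_M(x)\ge t$. On the other hand,
$$\Psi_t(x)\le1\wedge\frac{64\Lambda^2g(x)}{t^2},\qquad\Psi_t(x)=0\ \text{ if }t>2k_M\sqrt{g(x)} .$$
The function $\Psi=4\sum_tt^2\Psi_t$ is a cndf with finite Lévy measure. Summing separately over $t\le\sqrt{g(x)}$ and over $\sqrt{g(x)}<t\le2k_M\sqrt{g(x)}$, we find
$$N_M(x)^2\le\Psi(x)\le C\Lambda^2\log(k_M)\,g(x).$$
Here $\Lambda^2\log k_M=O(\log^3M)$, so $\Phi_M=D_*(M)\Psi$ satisfies d). ∎

**Corollary 6.2.** *If $\sqrt g$ is even and subadditive on $\mathbb Z^d$, then $s_1(1+\epsilon)\le C\epsilon^{-4}\Lambda^8$ for all $\epsilon\in(0,1]$.*

*Proof.* Here $N_M\ge\sqrt g$. If $g(x)>(1+\epsilon)g(y)$, then
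$$N_M(x-y)\ge\sqrt{g(x)}-\sqrt{g(y)}\ge\frac\epsilon4\sqrt{g(x)} .$$
So $D_{1+\epsilon}\le16\epsilon^{-2}$. Now apply (12) and Theorem 4.1 with $\epsilon/3$ and $\lambda=1+\epsilon/3$. ∎

The corollary covers all translation invariant metrics on $\mathbb Z^d$ and their squares. For the special case of cndfs, better bounds are known [18].

**Example 6.3.** Let $\theta$ be irrational, and let $\langle x\rangle$ be the distance from $\theta x$ to $\mathbb Z$. The denominators $a$ of the convergents of $\theta$ satisfy $\langle a\rangle<1/a$.

a) The function $\langle x\rangle^\alpha$ is one-pass tractable for $0<\alpha\le2$, by Corollary 6.2. For $\alpha>2$ it is intractable in any fixed number of passes. Indeed, $m=\lfloor a/2\rfloor$ satisfies $\langle ma\rangle=m\langle a\rangle$, so $D_*(a^2)\ge m^{\alpha-2}$.

b) The function $g(x)=(2+(-1)^x)\langle x\rangle^2$ has $D_*\le3$, so it is two-pass tractable. It is not one-pass tractable. Infinitely many denominators $a$ are odd, and along these $g(2)/g(2+a)\to3$. Hence $D_2(a+2)\ge g(2)\,a^2$ for infinitely many $a$.

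## 7 Streams without deletions

The proof of Theorem 5.1 relies on deletions, but the zero–one laws do not. The three reductions below are of the kind used in [2, 8, 9]. They rest on two known lower bounds for public-coin protocols with error $1/3$.

- **Disjointness** [12, 16]. Suppose $k\ge2$ players hold subsets of $[m]$ which are either pairwise disjoint, or have one common element and are otherwise disjoint. Deciding which case occurs takes at least $cm/k$ bits of communication in total.
- **Index** [17]. Suppose Alice holds $A\subset[m]$ and Bob holds $i\in[m]$. A single message from Alice which lets Bob decide whether $i\in A$ has at least $cm$ bits.

**Theorem 7.1.** *Let $\mathbb D=\mathbb N_0^d$ and $p\ge1$. If $g$ is $p$-pass tractable on streams without deletions, then it is $p$-pass tractable on all streams. Thus Theorem 6.1 holds unchanged for streams without deletions.*

*Proof.* Fix an accuracy, let $M$ be large, and put $\epsilon=\epsilon(M)$ and $\lambda=1+\epsilon/5$. Take a $p$-pass $\lambda$-approximation for streams without deletions, with $n=k_M^2M$ indices and frequencies in $S'=S_{k_MM}$. Its space $s$ is small as a function of $M$. Put $K=Cps$ with a sufficiently large constant $C$. We may assume that $K\le M$.

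The following inequalities hold whenever all arguments of $g$ lie in $S'$:
$$g(a_1+\dots+a_k)\le Kk^2\max_jg(a_j)\qquad(1\le k\le k_M), \tag{13}$$
$$g(x)\le K\max\{g(b),g(x+b)\}, \tag{14}$$
and, if $p=1$,
$$\max\{g(x),g(x+b)\}\le\lambda\big(\min\{g(x),g(x+b)\}+Kg(b)\big). \tag{15}$$

Suppose that (13) fails, so that $k\ge2$. Take $m=\lfloor Kk^2/2\rfloor\le n$, and let player $j$ insert $a_j$ at every element of the $j$th set. Disjoint sets give $F\le m\max_jg(a_j)$, while a common element gives $F>2m\max_jg(a_j)$. So the algorithm solves Disjointness with $2pks$ bits, which is impossible for large $C$.

Suppose that (14) fails, and take $m=\lfloor K/2\rfloor$. Alice inserts $x$ on her set, and Bob inserts $b$ on the complement of his set in $[m]$. For disjoint sets all frequencies lie in $\{0,b,x+b\}$, while a common element has frequency $x$. This contradicts the Disjointness bound for $k=2$.

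Suppose that (15) fails, and take $m=\lfloor K\rfloor$. Alice inserts $b$ on $A$, and Bob inserts $x$ at $i$. Up to a summand in $[0,Kg(b)]$, the sum $F$ equals $g(x+b)$ if $i\in A$ and $g(x)$ otherwise. So the algorithm solves Index with $s$ bits, which is again impossible.

Now let $x,y\in S_M$ and $\nu=N_M(x-y)$. Choose an optimal representation $x-y=\sum_j\pm a_j$ with fewer than $k_M$ terms. Let $b_+$ and $b_-$ be the sums of the $a_j$ with positive and with negative sign. Then $x+b_-=y+b_+\in S'$.

Put $l_0=\lceil\log_2k_M\rceil$ and sort the terms of $b_+$ into classes $0,\dots,l_0$. Class $l<l_0$ holds those with $2^{-l-1}\nu<\sqrt{g(a_j)}\le2^{-l}\nu$, and class $l_0$ holds the rest. Class $l$ has at most $2^{l+1}$ members, each with $g(a_j)\le4^{-l}\nu^2$. Apply (13) first within each class and then to the class sums. Treating $b_-$ in the same way, we get
$$g(b_\pm)\le K'\nu^2,\qquad K'=4K^2(l_0+1)^2 .$$

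For $y=0$, inequality (14) with $b=b_-$ gives $g(x)\le KK'\nu^2$. So $D_*(M)$ is small. If $p=1$, we apply (15) to $(x,b_-)$ and to $(y,b_+)$ and obtain
$$g(x)\le\lambda^2g(y)+3KK'\nu^2 .$$
Since $\lambda^2\le1+\epsilon/2$, the condition $g(x)>(1+\epsilon)g(y)$ then forces $g(x)\le12\epsilon^{-1}KK'\nu^2$. So $D_{1+\epsilon(M)}(M)$ is small. In either case Theorem 6.1 completes the proof. ∎

**Remark 7.2.** a) We used only that small functions are $o(m)$, include the constants and the logarithm, and are closed under products and polynomial substitutions. Hence Theorems 6.1 and 7.1 remain true if "small" means $(\log m)^{O(1)}$, which is the scale considered in [9].

b) Some authors require the bound $M$ for all intermediate frequencies as well. This does not change the zero–one laws, because the streams in our lower bounds have polynomial length.

## 8 Conclusion

For every $g\ge0$ with $g(0)=0$, the space needed to approximate (1) is governed by one shortest-path quantity: the cost of writing a frequency, or a difference of two frequencies, as a signed sum of cheap ones. A short representation gives a hard input. If there is none, a suitable Lévy measure shows that CountSketch succeeds. This classifies the functions left open in [8] and extends the classification to vector-valued frequencies.

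Theorem 6.1 d) confirms the expectation of [18] that the Lévy–Khintchine formula governs tractability. It is a statement about two-sided comparison with a cndf, and we make no claim about the particular decomposition method proposed there.

We have not optimized the powers of $\Lambda$ and $1/\epsilon$. For streams without deletions we obtain the zero–one laws, but not the exact order of the space needed by an intractable function.

## References

[1] Aharoni, I., Maurey, B., Mityagin, B.S.: Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces. Israel J. Math. **52**, 251–265 (1985)

[2] Alon, N., Matias, Y., Szegedy, M.: The space complexity of approximating the frequency moments. J. Comput. System Sci. **58**, 137–147 (1999). Preliminary version in STOC 1996

[3] Andoni, A., Krauthgamer, R., Razenshteyn, I.: Sketching and embedding are equivalent for norms. SIAM J. Comput. **47**, 890–916 (2018)

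[4] Bar-Yossef, Z., Jayram, T.S., Kumar, R., Sivakumar, D.: An information statistics approach to data stream and communication complexity. J. Comput. System Sci. **68**, 702–732 (2004)

[5] Böttcher, B., Keller-Ressel, M., Schilling, R.L.: Detecting independence of random vectors: generalized distance covariance and Gaussian covariance. Mod. Stoch. Theory Appl. **5**, 353–383 (2018)

[6] Bourgain, J.: On Lipschitz embedding of finite metric spaces in Hilbert space. Israel J. Math. **52**, 46–52 (1985)

[7] Braverman, V., Chestnut, S.R.: Universal sketches for the frequency negative moments and other decreasing streaming sums. In: APPROX/RANDOM (2015)

[8] Braverman, V., Chestnut, S.R., Woodruff, D.P., Yang, L.F.: Streaming space complexity of nearly all functions of one variable on frequency vectors. In: PODS (2016)

[9] Braverman, V., Ostrovsky, R.: Zero-one frequency laws. In: STOC (2010)

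[10] Charikar, M., Chen, K., Farach-Colton, M.: Finding frequent items in data streams. Theoret. Comput. Sci. **312**, 3–15 (2004)

[11] Grinberg, V.S., Sevast'yanov, S.V.: Value of the Steinitz constant. Funct. Anal. Appl. **14**, 125–126 (1980)

[12] Gronemeier, A.: Asymptotically optimal lower bounds on the NIH-multi-party information complexity of the AND-function and disjointness. In: STACS (2009)

[13] Guha, S., Indyk, P., McGregor, A.: Sketching information divergences. Mach. Learn. **72**, 5–19 (2008)

[14] Indyk, P.: Stable distributions, pseudorandom generators, embeddings, and data stream computation. J. ACM **53**, 307–323 (2006)

[15] Indyk, P., Woodruff, D.P.: Optimal approximations of the frequency moments of data streams. In: STOC (2005)

[16] Jayram, T.S.: Hellinger strikes back: a note on the multi-party information complexity of AND. In: APPROX/RANDOM (2009)

[17] Kremer, I., Nisan, N., Ron, D.: On randomized one-round communication complexity. Comput. Complexity **8**, 21–49 (1999)

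[18] Pettie, S., Wang, D.: Sketching, moment estimation, and the Lévy–Khintchine representation theorem. In: ITCS (2025)

[19] Savitch, W.J.: Relationships between nondeterministic and deterministic tape complexities. J. Comput. System Sci. **4**, 177–192 (1970)

[20] Tessera, R.: Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces. Comment. Math. Helv. **86**, 499–535 (2011)
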